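\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\cm}{\check{\mathfrak m}}
\newcommand{\cn}{\check{\mathfrak n}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Intertwining operators on Arthur packets\\ of real reductive groups}
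\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the intertwining operators attached to a member of an Arthur packet, normalized by the $L$-functions of the Arthur parameter, are holomorphic on a neighborhood of the closed positive chamber. This holds for every real reductive group. We also show that the image of the long operator is semisimple and lies in the expected packet. Both results follow from a microlocal bound on poles that is valid for all irreducible representations.
\end{abstract}

\section{Introduction and the main results}

Barbasch, Ma, Sun and Zhu proved that the special unipotent representations of real classical groups are unitary \cite{BMSZ2}. They then treated spin groups \cite{BMSZ3}, whose genuine special unipotent representations turn out to be summands of unitary degenerate principal series. Adams, Ionov, Mason-Brown and Vogan have since established the unitarity of all Arthur packets of real groups \cite{AIMV}.

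Arthur's conjectures \cite{ArUni} concern automorphic forms, where these packets also occur in analytic families, as inducing data for Eisenstein series. The poles of such a series are governed by global $L$-functions, provided that the local intertwining operators have no poles once they are normalized by the Arthur parameter. This is known for tempered packets \cite{ArInt} and for general linear groups \cite{MW}. For $p$-adic classical groups it was proved by M\oe glin, who also studied the images \cite{Mo1,Mo2}; her global applications restrict the archimedean components. To our knowledge the archimedean statement has been open, even for classical groups. The difficulty is that a member of a packet has its own Langlands parameter, whose normalizing factor usually differs from that of the packet.

In this paper we prove the archimedean statement for all real reductive groups, without case analysis. The argument has two steps. We first bound the order of a pole by the weights of a mixed Hodge module. We then compute these weights on the dual side, where they are controlled by a characteristic cycle.

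\medskip

Let $G$ be the group of real points of a connected reductive group over $\R$, with maximal compact subgroup $K$. Complex groups are included by restriction of scalars. Representations are Harish-Chandra modules of finite length.

Fix a Levi subgroup $M$. Let $\check A$ be the identity component of the group of Galois invariants in the center of $\check M$, and put $\fa^*=\operatorname{Lie}\check A$. An element $\nu\in\fa^*$ twists a representation $\pi$ of $M$ to $\pi_\nu$, and a Langlands parameter $\phi$ of $M$ to $\phi_\nu(w)=\phi(w)|w|^\nu$.

For a parabolic subgroup $P$ with Levi factor $M$, write $\bar P$ for its opposite, $I_P$ for normalized induction, and $\cn_P\subset\cg$ for the dual nilradical. If $\pi$ is irreducible, we have the standard intertwining operators
\[
J_{P'|P}(\pi_\nu)\colon I_P(\pi_\nu)\longrightarrow I_{P'}(\pi_\nu),
\]
which are meromorphic in $\nu$. The normalizing factor attached to $\phi$ is
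\[
r_{P'|P}(\phi)=\frac{L(0,\cn_{P'|P}\circ\phi)}{\epsilon(0,\cn_{P'|P}\circ\phi)\,L(1,\cn_{P'|P}\circ\phi)},
\qquad \cn_{P'|P}:=\cn_P\cap\cn_{\bar P'}.
\]
The $\epsilon$-factor has no zeros or poles and will play no role.

Adams, Barbasch and Vogan \cite{ABV} attach to $\phi$ a micro-packet $\Pi_\phi(M)$, which contains the $L$-packet; see Section \ref{sec:abv}. An Arthur parameter $\psi\colon W_\R\times\mathrm{SL}_2(\C)\to{}^LM$ is bounded on $W_\R$, and its packet is $\Pi_\psi(M):=\Pi_{\phi_\psi}(M)$, where
\[
\phi_\psi(w)=\psi\bigl(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\bigr).
\]
For $\pi\in\Pi_\psi(M)$, put
\[
R_{P'|P}(\pi,\psi,\nu):=r_{P'|P}(\phi_{\psi,\nu})^{-1}J_{P'|P}(\pi_\nu).
\]

\begin{theorem}\label{thm:hol}
Let $\pi\in\Pi_\psi(M)$, and let $\kappa$ run over the weights of $\check A$ on $\cn_{P'|P}$.

\noindent (a) The operator $R_{P'|P}(\pi,\psi,\nu)$ is holomorphic wherever $\Re\langle\nu,\kappa\rangle>-1$ for all $\kappa$.

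\noindent (b) It is bijective wherever $|\Re\langle\nu,\kappa\rangle|<1$ for all $\kappa$.
\end{theorem}

The constant $1$ is optimal already for $\mathrm{SL}_2(\R)$. The margin beyond the positive chamber is useful. Local components of global parameters for classical groups are only known to be bounded up to twists by exponents less than $1/2$. Theorem \ref{thm:hol}, applied to a smaller Levi subgroup, still gives holomorphy on the closed positive chamber for the corresponding induced representations.

Our second result locates the image of the long operator. We view parameters of $M$ also as parameters of $G$.

\begin{theorem}\label{thm:image}
Let $\pi\in\Pi_\psi(M)$, and suppose that $\Re\langle\nu,\kappa\rangle>-1$ for all weights $\kappa$ of $\cn_P$.

\noindent (a) The image of $R_{\bar P|P}(\pi,\psi,\nu)$ is a direct sum of members of $\Pi_{\phi_{\psi,\nu}}(G)$.

\noindent (b) If $\phi_{\psi,\nu}$ is conjugate to $\phi_{\psi^+}$ for an Arthur parameter $\psi^+$ of $G$, then the image is a direct sum of members of $\Pi_{\psi^+}(G)$. In particular it is unitary.
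\end{theorem}

When $\psi^+$ is trivial on $\C^\times\subset W_\R$, the image in (b) consists of special unipotent representations. It need not be irreducible, as the Siegel degenerate principal series of $\mathrm{Sp}(2n,\R)$ shows \cite{KR}. It may also be zero, and we do not give a criterion for nonvanishing.

We also obtain complementary series of Stein type for all Arthur packets.

\begin{corollary}\label{cor:cs}
Let $\pi\in\Pi_\psi(M)$, and suppose that $I_P(\pi)$ is irreducible. Let $w\in N_G(M)/M$ satisfy $w\pi\cong\pi$. Then $I_P(\pi_\nu)$ is unitary for every real $\nu$ such that $w\nu=-\nu$ and $|\langle\nu,\kappa\rangle|<1$ for all weights $\kappa$ of $\cn_P$.
\end{corollary}

This applies, for example, to the genuine special unipotent representations of $\mathrm{Spin}(p,p)$ with $p$ odd, which are irreducible degenerate principal series by \cite{BMSZ3}.

\medskip

These results are special cases of a statement about arbitrary irreducible representations. Let $\phi$ be a Langlands parameter of $M$. Write $W_\R=\C^\times\cup j\C^\times$ and
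\[
\phi(z)=z^\lambda\bar z^{\lambda'}\quad(z\in\C^\times),\qquad y=\exp(\pi i\lambda)\phi(j).
\]
Then $\lambda'=\Ad(y)\lambda$ and $y^2=\exp(2\pi i\lambda)$. For $p,q\in\Z$, let $\cg_{p,q}$ be the joint eigenspace of $(\lambda,\lambda')$ in $\cg$ with eigenvalues $(p,q)$. Put
\begin{equation}\label{eq:hV}
\fh=\Bigl(\bigoplus_{p,q\ge0}\cg_{p,q}\Bigr)^{y=1},\qquad
V=\Bigl(\bigoplus_{p,q\ge1}\cg_{p,q}\Bigr)^{y=-1}.
\end{equation}
Fix $P$. Superscripts $+,0,-$ denote the parts of an $\check A$-module whose weights occur in $\cn_P$, $\cm$, $\cn_{\bar P}$ respectively. For generic $\xi\in V^0$, define
\[
a(\phi)=\dim\ker(\ad\xi\colon\fh^-\to V^-),\qquad
d(\phi)=\dim\operatorname{coker}(\ad\xi\colon\fh^-\to V^-).
\]
Let $\bar d(\phi)$ be defined like $d(\phi)$, with $+$ in place of $-$. Finally, fix a cocharacter $\eta$ of $\check A$ that is positive on the weights of $\cn_P$.

\begin{theorem}\label{thm:main}
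Let $\phi$ be any Langlands parameter of $M$, and let $\pi\in\Pi_\phi(M)$.

\noindent (a) The pole of $J_{\bar P|P}(\pi_{t\eta})$ at $t=0$ has order at most $a(\phi)$.

\noindent (b) If $d(\phi)=0$, then the image of the coefficient of $t^{-a(\phi)}$ is a direct sum of members of $\Pi_\phi(G)$.

\noindent (c) The module $I_P(\pi)$ has a filtration with at most $d(\phi)+\bar d(\phi)+1$ nonzero layers, all of them semisimple.
\end{theorem}

The use of weights to study intertwining operators goes back to Beilinson and Bernstein \cite{BB93}, and we rely on the Hodge theory developed by Davis and Vilonen \cite{DV1,DV2}. Reading the order of a pole from a grading is familiar from the $R$-matrices of \cite{KKKO}. Part (a) is in the spirit of the conjectures of Lapid and M\'inguez \cite{LM} for $p$-adic $\mathrm{GL}_n$, where generic Hom spaces over preprojective algebras play the role of $\ker\ad\xi$. Restriction to fixed loci, as the operation dual to transfer, is a theme of \cite{ABV}.

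\section{Parameter spaces and normalizing factors}\label{sec:param}

Until Section \ref{sec:arthur} we fix $P$, $\eta$, $\phi$ and $\pi$ as in Theorem \ref{thm:main}.

\subsection{Micro-packets}\label{sec:abv}

We recall what we need from \cite[Chapters 1, 5, 6 and 19]{ABV}. Let $\sG$ be the identity component of the centralizer of $y^2$ in $\check G$. Let $\sK=\sG^y$, with Lie algebra $\fk$. The eigenspaces of $\lambda$ with eigenvalues in $\Z_{\ge0}$ span a parabolic subalgebra $x$ of $\operatorname{Lie}\sG$. Let $X$ be the variety of its conjugates.

The geometric parameter space is a disjoint union of spaces induced from such $\sK$-varieties. Each $z\in X$ comes from a Langlands parameter $\phi_z$ with the same element $y$. The stabilizer of $z$ in $\fk$, and the conormal space at $z$ to the orbit $\sK z$, are the spaces $\fh_z$ and $V_z$ given by \eqref{eq:hV} for $\phi_z$. Thus $\fh=\fh_x$ and $V=V_x$.

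An irreducible representation $\sigma$ with Langlands parameter $\phi_z$ corresponds to a simple perverse sheaf $\IC_\sigma$ supported on the closure of $\sK z$. The sheaf is equivariant for the preimage of $\sK$ in the covering of $\check G$ used in \cite{ABV}, and we suppress this covering from the notation. All simple equivariant perverse sheaves arise in this way from strong real forms. By definition, $\sigma\in\Pi_\phi(G)$ if and only if the conormal bundle of $\sK x$ occurs in the characteristic cycle of $\IC_\sigma$.

The corresponding objects for $M$ are $\sM=\sG\cap\check M$, $\sK_M=\sK\cap\sM$ and $X_M=\sM x$. The cocharacter $\eta$ takes values in $\sK$, and $X_M$ is a connected component of its fixed locus in $X$. The conormal space to $\sK_Mx$ in $X_M$ is $V^0$. Choose $x_\pi\in X_M$ in the open orbit of the support of $\IC_\pi$, so that $\phi_{x_\pi}$ is the Langlands parameter of $\pi$.

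\subsection{The order of a normalizing factor}

For $z\in X_M$, let $\rho(z)\in\Z$ be the order of the pole of $r_{\bar P|P}((\phi_z)_{t\eta})$ at $t=0$. A zero counts as a pole of negative order. Put
\[
k(z)=\dim\fh_z^+-\dim\fh_z^-.
\]

\begin{lemma}\label{lem:rho}
We have $\rho(z)=\dim\fh_z^--\dim V_z^-$. The sum $C:=\rho(z)+k(z)$ is independent of $z\in X_M$.
\end{lemma}

\begin{proof}
Let $U$ be a semisimple representation of $W_\R$, and define $U_{p,q}$ and $y$ as above. The orders of the poles of $L(s,U)$ at $s=0$ and $s=1$ are, respectively,
\[
\dim\Bigl(\bigoplus_{p,q\le0}U_{p,q}\Bigr)^{y=1}
\qquad\text{and}\qquad
\dim\Bigl(\bigoplus_{p,q\le-1}U_{p,q}\Bigr)^{y=-1}.
\]
It suffices to check this for irreducible $U$. For the character $|\cdot|^p\operatorname{sgn}^\varepsilon$ we have $L(s,U)=\Gamma_\R(s+p+\varepsilon)$ and $y=e^{\pi i(p+\varepsilon)}$. In dimension two, $L(s,U)=\Gamma_\C(s+\max(p,q))$ and $y$ exchanges the two weight lines. In both cases the claim is clear. Taking $U=\cn_P$, which is dual to $\cn_{\bar P}$, gives the first assertion.

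The exact sequence
\[
0\to\fh_z^+\to\fk^+\to(T_zX)^+\to(V_z^-)^*\to0
\]
shows that $\rho(z)+k(z)=\dim\fk^+-\dim(T_zX)^+$. This is constant on $X_M$.
\end{proof}

In particular,
\begin{equation}\label{eq:a}
a(\phi)=\rho(x)+d(\phi)=C-k(x)+d(\phi).
\end{equation}

\subsection{Minimal $K$-types}

The following lemma is standard.

\begin{lemma}\label{lem:tau}
Let $\sigma$ be a constituent of $I_P(\pi)$ with Langlands parameter $\phi_{x_\pi}$. Then $\sigma$ contains a $K$-type $\tau$ that has multiplicity one in $I_P(\pi)$. On the $\tau$-isotypic component, $J_{\bar P|P}(\pi_{t\eta})$ has a pole of order exactly $\rho(x_\pi)$ at $t=0$.
\end{lemma}

\begin{proof}
Realize $\pi$ as a Langlands subquotient of a module induced from an essentially square-integrable representation $\delta$. Then $\sigma$ is a Langlands subquotient of the module induced from $\delta$ to $G$. It therefore contains a minimal $K$-type $\tau$ of that module, and $\tau$ has multiplicity one \cite{Vg}.

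The operator $J_{\bar P|P}(\pi_{t\eta})$, divided by the factor attached to $\phi_{x_\pi}$, is induced by a product of normalized rank one operators $R_\alpha(z)$ for $\delta$ \cite[Sections 2 and 3]{ArInt}. We claim that each $R_\alpha(z)$ is regular and nonzero on $\tau$. For $\Re z>0$ it is holomorphic, and it is a factor of the long operator of a standard module whose Langlands quotient contains $\tau$. For $\Re z=0$ it is unitary. For $\Re z<0$ the claim follows from the functional equation.
\end{proof}

\subsection{Reduction to real infinitesimal character}\label{sec:real}

The imaginary part of $\lambda$ is fixed by $y$. Its centralizer defines a Levi subgroup $L$ of $G$ with $\sG\subset\check L$. Replacing $(G,M)$ by $(L,L\cap M)$ changes neither $X$, $X_M$, $\sK$ nor the numbers $a,d,\bar d$.

No root outside $L$ is integral. Hence induction from $L$ to $G$, and from $L\cap M$ to $M$, preserves irreducibility \cite{SV}, and it matches representations having the same perverse sheaf. In particular $\pi$ is induced from an irreducible representation $\pi_1$ of $L\cap M$. Rank one operators for roots outside $L$ are holomorphic and invertible at $t=0$. By the product formula, $J_{\bar P|P}(\pi_{t\eta})$ agrees, up to such invertible factors, with the operator induced from $J_{\bar P\cap L|P\cap L}((\pi_1)_{t\eta})$.

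It is therefore enough to prove Theorem \ref{thm:main} for $L$. After twisting by a unitary character, we assume in Sections \ref{sec:res}--\ref{sec:proof} that $\lambda$ is real.

\section{Hyperbolic restriction}\label{sec:res}

Let $Q\in\{P,\bar P\}$. Let $i\colon Y_Q\to X$ be the inclusion of the orbit of $x$ under $\sG\cap\check Q$, and let $p\colon Y_Q\to X_M$ be the projection. For a $\sK$-equivariant complex $F$ on $X$, put
\[
\res_QF=p_!i^*F.
\]
The variety $Y_Q$ is the attracting set of $X_M$ for $\eta^{\pm1}$. By Braden's theorem \cite{Br}, $\res_Q$ preserves purity, so it takes simple perverse sheaves to semisimple complexes. Moreover
\begin{equation}\label{eq:braden}
\res_{\bar P}\cong\mathbb D\circ\res_P\circ\mathbb D,
\end{equation}
where $\mathbb D$ is Verdier duality.

\begin{lemma}\label{lem:lead}
Let $z\in X_M$, and let $F$ be the intersection complex of an equivariant local system $\mathcal L$ on $\sK z$. Near $z$,
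\[
\res_PF\cong\mathcal L|_{\sK_Mz}[\dim\sK_Mz+k(z)].
\]
The same holds for $\bar P$ with $-k(z)$ in place of $k(z)$. Every irreducible equivariant local system on $\sK_Mz$ occurs in $\mathcal L|_{\sK_Mz}$ for some irreducible $\mathcal L$.
\end{lemma}

\begin{proof}
Put $n^\pm=\dim\fk^\pm-\dim\fh_z^\pm$. Then $\dim\sK z=\dim\sK_Mz+n^++n^-$. The points of the support of $F$ that are attracted to $z$ lie in $\sK z$ and form an affine space of dimension $n^+$. Since $\dim\fk^+=\dim\fk^-$, the resulting shift is $n^--n^+=k(z)$.

The stabilizer of $z$ in $\sK_M$ is the centralizer of $\eta$ in its stabilizer in $\sK$. Centralizers of tori in connected groups are connected, so the map of component groups is injective. This gives the last assertion.
\end{proof}

The next estimate is the only place where the characteristic cycle of $\IC_\pi$ is used.

\begin{proposition}\label{prop:micro}
Let $F$ be a simple equivariant perverse sheaf on $X$. Let $E$ be one on $X_M$ whose characteristic cycle contains the conormal bundle of $\sK_Mx$. If $E[k]$ is a summand of $\res_PF$, then
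\[
k\ge k(x)-d(\phi).
\]
If $d(\phi)=0$ and $k=k(x)$, then the characteristic cycle of $F$ contains the conormal bundle of $\sK x$.
\end{proposition}

\begin{proof}
Write $d=d(\phi)$ and $v^\bullet=\dim V^\bullet$.

\emph{Step 1.} Specialize $F$ to the normal bundle of $\sK x$, restrict to the fiber at $x$, and take the Fourier transform. After a shift, this gives a perverse sheaf $\hat F$ on $V$ that is equivariant for the stabilizer of $x$. Its generic rank is the multiplicity of the conormal bundle of $\sK x$ in the characteristic cycle of $F$ \cite{KS}.

The same construction on $X_M$, followed by the stalk at a generic $\xi\in V^0$, gives a functor $\mu_\xi$. We normalize it so that it takes perverse sheaves to degree $0$. By hypothesis $\mu_\xi(E)\neq0$.

Specialization is a nearby cycle functor on the deformation to the normal cone, so it commutes with hyperbolic restriction \cite[Theorem 3.3]{Ri}. On the normal bundle, equivariance reduces hyperbolic restriction, up to a shift, to the corresponding operation on the fiber $N=V^*$. That operation is restriction to $N^0\oplus N^+$ followed by integration along $N^+$. The annihilator of $N^0\oplus N^+$ in $V$ is $V^+$. The compatibility of the Fourier transform with linear maps now gives
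\[
\mu_\xi(\res_PF)\cong R\Gamma_c(\xi+V^+,\hat F)[c],
\]
with $c$ independent of $F$.

To find $c$, take for $F$ the intersection complex of $\sK x$ with constant coefficients. Then $\hat F=\C_V[\dim V]$, whose cohomology with compact support on $\xi+V^+$ lies in degree
\[
n_0:=v^+-v^0-v^-.
\]
By Lemma \ref{lem:lead}, the left side lies in degree $-k(x)$. Hence, for general $F$, a summand $E[k]$ of $\res_PF$ forces
\begin{equation}\label{eq:nonzero}
H_c^{\,n_0+k(x)-k}(\xi+V^+,\hat F)\neq0.
\end{equation}

\emph{Step 2.} Let $S\subset V$ be closed and stable under the stabilizer of $x$. We claim that, for generic $\xi$, the set $S\cap(\xi+V^+)$ is empty or has dimension at most
\begin{equation}\label{eq:dim}
\dim S-v^0-(v^--d).
\end{equation}
Only the components $S'$ of $S\cap(V^0\oplus V^+)$ that dominate $V^0$ contribute, and they contribute fibers of dimension $\dim S'-v^0$. Such a component is closed and stable under $\eta$, so it contains $V^0$.

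Choose a subspace $\mathfrak u\subset\fh^-$ of dimension $v^--d$ on which $\ad\xi$ is injective. The map
\[
\mathfrak u\times(V^0\oplus V^+)\to V,\qquad(Z,\zeta)\mapsto\Ad(\exp Z)\zeta
\]
is an immersion at $(0,\xi)$, and it sends $\mathfrak u\times S'$ into $S$. Thus $\dim S\ge\dim S'+v^--d$, which proves the claim.

\emph{Step 3.} Let $S_i$ be the closure of the support of $\mathcal H^i\hat F$. Since $\hat F$ is perverse, $\dim S_i\le-i$. Suppose that $H_c^l(\xi+V^+,\mathcal H^i\hat F)\neq0$, and put $e=\dim(S_i\cap(\xi+V^+))$. Then $l\le2e$ and $e\le v^+$. By \eqref{eq:dim},
\[
i+l\le(-e-v^0-v^-+d)+2e\le n_0+d.
\]
Together with \eqref{eq:nonzero}, this gives $k\ge k(x)-d$.

If $d=0$ and $k=k(x)$, then equality holds for some $(i,l)$. In that case $e=v^+$, and \eqref{eq:dim} gives $\dim S_i\ge\dim V$. So $\hat F$ has nonzero generic rank.
\end{proof}

\section{Weights of induced representations}\label{sec:weights}

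For $Q\in\{P,\bar P\}$, let $\hat I_Q$ be the completion at $t=0$ of the family $I_Q(\pi_{t\eta})$. Its $K$-isotypic components are free of finite rank over $\C[[t]]$, and $\hat I_Q/t\hat I_Q=I_Q(\pi)$.

For generic $t$ no root outside $M$ is integral, so $I_Q(\pi_{t\eta})$ is irreducible \cite{SV}. Consequently the $\C[[t]]$-linear homomorphisms between any two of these families form a free module of rank one.

We say that a map of filtered modules \emph{has degree at least $m$} if it sends $F^k$ into $F^{k+m}$ for all $k$.

\begin{proposition}\label{prop:weights}
The modules $\hat I_P$ and $\hat I_{\bar P}$ have decreasing filtrations $F^\bullet$ by submodules with the following properties.

\noindent (a) We have $F^k\cap t\hat I_Q=tF^{k-2}$. The induced filtration of $I_Q(\pi)$ is finite, and its layers $\gr^kI_Q(\pi)$ are semisimple.

\noindent (b) The multiplicity of $\sigma$ in $\gr^kI_Q(\pi)$ equals the multiplicity of $\IC_\pi[k]$ in $\res_Q\IC_\sigma$.

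\noindent (c) There are maps $u\colon\hat I_P\to\hat I_{\bar P}$ and $u'\colon\hat I_{\bar P}\to\hat I_P$, of degrees at least $m$ and $m'$, such that $u'u$ is a unit times $t^{(m+m')/2}$.
\end{proposition}

Shifting either filtration preserves (a) and (c). It therefore suffices to prove (b) up to a shift of $k$ that is independent of $\sigma$. We assume until Section \ref{sec:sing} that $\lambda$ is regular for $G$, so that $X$ is the full flag variety of $\sG$.

\subsection{Mixed Hodge modules and Vogan duality}\label{sec:facts}

Localization at the dominant representative of $\lambda$ identifies representations with $K_\C$-equivariant monodromic $\mathcal D$-modules on the base affine space of $G_\C$. Since $\lambda$ is real, every irreducible module underlies a pure complex Hodge module \cite{DV1,DV2}. For a mixed Hodge module $\mathcal M$, put
\[
F^k=W_{-k},\qquad[\mathcal M]=\sum_kv^k[\gr^k\mathcal M].
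\]
We use the following known facts.

\begin{enumerate}
\item[(F1)] The intertwining functors of Beilinson and Bernstein move a twisting parameter to the dominant chamber without changing derived global sections \cite{BB83}. They lift to mixed Hodge modules; see \cite[Section 3]{DM}. The functors for non-integral roots are equivalences that preserve Langlands parameters, and they preserve weights up to a uniform shift. Modulo these, an intertwining functor is a product of functors $\mathcal I_s$, where $s$ runs over simple reflections of the integral Weyl group.

\item[(F2)] Up to a fixed power of $v$, the functor $\mathcal I_s$ acts on classes by $b_s-v^{-1}$, where $b_s$ is the graded wall-crossing operator. Let $\varpi_s$ be the $\mathbb P^1$-fibration of $X$ attached to $s$. The coefficient of $v^k\sigma$ in $b_s\sigma'$ is the multiplicity of $\IC_{\sigma'}[k]$ in $\varpi_s^*\varpi_{s*}\IC_\sigma[1]$.

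\item[(F3)] Let $\nabla_\gamma$ be the costandard module with socle $\gamma$ in degree $0$. Let $(O_\gamma,\mathcal L_\gamma)$ be the orbit and the local system defining $\IC_\gamma$. The coefficient of $v^k\sigma$ in $[\nabla_\gamma]$ is the multiplicity of $\mathcal L_\gamma[\dim O_\gamma+k]$ in the $!$-restriction of $\IC_\sigma$ to $O_\gamma$.
\end{enumerate}

Facts (F2) and (F3) combine the Lusztig--Vogan description of the mixed Grothendieck group \cite{LV,DV1} with Vogan duality \cite{V4}, \cite[Chapters 15--17]{ABV}. They hold equally for $M$.

\subsection{Construction of the filtration}

The open $K_\C$-orbit on $G_\C/Q_\C$ is the affine variety $K_\C/(K_\C\cap M_\C)$. Let $\jmath$ be the inclusion of its preimage in the base affine space. The localization of $\pi$ extends equivariantly to a pure Hodge module $\mathcal M$ on this preimage. We have $R\Gamma(\jmath_*\mathcal M)=I_Q(\pi)$, with the twisting parameter determined by $Q$ and $\pi$; compare \cite{HMSW}. This parameter need not be dominant.

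View $\eta$ as an algebraic character of $M$. Its square defines a $K_\C$-invariant invertible function $f$ on the same open set. Let $\mathcal L_n$ be the standard unipotent variation of mixed Hodge structure of rank $n$ on $\C^\times$, as in \cite{BB93}. It is free over $\C[t]/(t^n)$, and $t$ is a morphism to its Tate twist by $-1$. After rescaling $t$, tensoring with $f^*\mathcal L_n$ corresponds to twisting $\pi$ by $t\eta$.

Apply the intertwining functor to $\jmath_*(\mathcal M\otimes f^*\mathcal L_n)$. The result is a complex $\mathcal M_{Q,n}$ of mixed Hodge modules at the dominant parameter, with derived global sections $\hat I_Q/t^n\hat I_Q$. Since localization is an equivalence there, the complex is concentrated in degree $0$.

The weight filtrations define $F^\bullet$ in the limit over $n$. Morphisms of mixed Hodge modules are strict, and pure modules are semisimple. This proves (a).

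\subsection{Proof of (b)}

Every component of the fixed locus of $\eta$ in $X$ is a copy of the flag variety of $\sM$. Choose components $X_0,\dots,X_l=X_M$, with $(\sG\cap\check Q)$-orbits $Y_0,\dots,Y_l$, as follows. The orbit $Y_0$ is open, $\dim Y_{i+1}=\dim Y_i-1$, and $Y_i\cup Y_{i+1}$ is a union of fibers of $\varpi_{s_i}$ for a simple reflection $s_i$.

Placed on $X_i$, the sheaf $\IC_\pi$ defines an irreducible representation $\pi^i$ of $M$. The $\pi^i$ are translates of one another, so their localizations differ only by line bundles. Let $\res_i$ be the hyperbolic restriction along $Y_i$, and put
\[
\Phi_i=\sum_{\sigma,k}\,[\res_i\IC_\sigma:\IC_\pi[k]]\;v^k\sigma.
\]
We show by induction that $[I_Q(\pi^i)]=\Phi_i$ up to a power of $v$.

For $i=0$ the twisting parameter of $\jmath_*\mathcal M$ is integrally dominant. The functor $\jmath_*$ is exact, and it takes costandard modules of $M$ to the costandard modules of $G$ with the same parameters.

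On the dual side $Y_0$ is open, so by contraction $\res_0$ is the $!$-restriction to $X_0$. For $z\in X_0$, the stabilizers of $z$ in $\sK$ and in $\sK_M$ have the same component group, and $\dim\sK z-\dim\sK_Mz=\dim\fk^+$ is constant. Thus the costalks of $\res_0\IC_\sigma$ are those of $\IC_\sigma$, up to a constant shift. By (F3) for $M$ and for $G$, the asserted formula holds for all costandard modules of $M$, with the same power of $v$. It follows for $\pi^0$ by linearity.

For the inductive step, write $s=s_i$. Facts (F1) and (F2) give
\[
[I_Q(\pi^{i+1})]=(b_s-v^{-1})[I_Q(\pi^i)]
\]
up to a power of $v$. Let $Y=\varpi_s(Y_i)$. Then $Y_i\to Y$ is an $\mathbb A^1$-bundle and $Y_{i+1}\to Y$ is an isomorphism. The projections to the flag variety of $\sM$ factor through $Y$. For a simple perverse sheaf $F$, the triangle attached to $Y_i\cup Y_{i+1}$ splits by purity, and so
\[
\res_i(\varpi_s^*\varpi_{s*}F[1])\cong p_!(\varpi_{s*}F|_Y)[-1]\cong(\res_iF\oplus\res_{i+1}F)[-1].
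\]
By (F2), this says that $(b_s-v^{-1})\Phi_i=v^{-1}\Phi_{i+1}$. The induction is complete.

\subsection{Proof of (c)}

Let $H_n$ be the space of equivariant $\mathcal D$-module maps $\mathcal M_{P,n}\to\mathcal M_{\bar P,n}$ that commute with $t$. It carries a mixed Hodge structure, for which evaluation, composition and truncation are morphisms.

The limit $H=\varprojlim H_n$ is free of rank one over $\C[[t]]$. Let $u$ be a generator. The stable image in $H_n$ is $H/t^nH$, which is therefore a mixed Hodge substructure. The line $H/tH$ is pure of some weight $-m$, and $t^iH/t^{i+1}H$ then has weight $-m-2i$. Hence $u$ has weight at most $-m$, that is, degree at least $m$.

Define $H'$, $u'$ and $m'$ in the same way, with $P$ and $\bar P$ exchanged. Write $u'u$ as a unit times $t^e$. Composition identifies $H'\otimes_{\C[[t]]}H$ with $t^e\C[[t]]$, compatibly with mixed Hodge structures. Comparing the highest weights gives $m+m'=2e$.

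\subsection{Singular infinitesimal character}\label{sec:sing}

For general $\lambda$, add an integral weight to obtain a regular $\tilde\lambda$ whose integral chamber has $\lambda$ in its closure. There is an irreducible representation $\tilde\pi$ of $M$ that translates to $\pi$. The translation functor of $G$ from $\tilde\lambda$ to $\lambda$ is exact, and it sends irreducible modules to irreducible modules or to zero. For both choices of $Q$, it takes the family induced from $\tilde\pi$ to $\hat I_Q$; see \cite[Chapter 7]{Vg}. Applying it to the filtrations and to $u,u'$ gives (a) and (c).

Let $\varpi\colon\tilde X\to X$ and $\varpi_M\colon\tilde X_M\to X_M$ be the projections from the full flag varieties. The irreducible modules that survive translation correspond to the shifted pullbacks of the sheaves $\IC_\sigma$, and $\IC_{\tilde\pi}$ is the shifted pullback of $\IC_\pi$ \cite[Chapters 8 and 16]{ABV}. The $(\sG\cap\check Q)$-orbit of $\tilde X_M$ is an affine space bundle over $Y_Q\times_{X_M}\tilde X_M$. Hence $\res_Q\varpi^*\cong\varpi_M^*\res_Q$ up to a constant shift, and (b) follows from the regular case. This proves Proposition \ref{prop:weights}.

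\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Write $d=d(\phi)$, $\bar d=\bar d(\phi)$ and $J=J_{\bar P|P}(\pi_{t\eta})$. Apply Proposition \ref{prop:micro} for both parabolic subgroups. Verdier duality preserves characteristic cycles, so \eqref{eq:braden} turns these lower bounds into upper bounds. By Proposition \ref{prop:weights}(b), we obtain
\begin{equation}\label{eq:range}
\begin{aligned}
\gr^kI_P(\pi)\neq0&\implies k(x)-d\le k\le k(x)+\bar d,\\
\gr^kI_{\bar P}(\pi)\neq0&\implies k\le-k(x)+d.
\end{aligned}
\end{equation}
The first line proves part (c).

\begin{lemma}\label{lem:degree}
If $t^pJ$ is regular at $t=0$, then it has degree at least $2(p-C)$.
\end{lemma}

\begin{proof}
Put $k_\pi=k(x_\pi)$. By Lemma \ref{lem:lead} and Proposition \ref{prop:weights}(b), the module $I_P(\pi)$ has a constituent $\sigma$ with Langlands parameter $\phi_{x_\pi}$. It lies in degree $k_\pi$ in $I_P(\pi)$, and in degree $-k_\pi$ in $I_{\bar P}(\pi)$.

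Choose $\tau$ as in Lemma \ref{lem:tau}. Its multiplicity spaces in $\hat I_P$ and $\hat I_{\bar P}$ are free of rank one, with generators in degrees $k_\pi$ and $-k_\pi$. Let $u$ act on them by a unit times $t^b$. Then $u'$ acts by a unit times $t^{(m+m')/2-b}$. The degree conditions on $u$ and $u'$ give
\[
2b-k_\pi\ge k_\pi+m\qquad\text{and}\qquad m+m'-2b+k_\pi\ge-k_\pi+m'.
\]
Therefore $2b=m+2k_\pi$.

The operator $J$ is a $\C((t))$-multiple of $u$. By Lemma \ref{lem:tau}, it is a unit times $t^{-\rho(x_\pi)-b}u$. By Proposition \ref{prop:weights}(a), multiplication by $t$ raises the degree of a map by $2$, and division by $t$, when possible, lowers it by $2$. So $t^pJ$ has degree at least
\[
m+2\bigl(p-\rho(x_\pi)-b\bigr)=2\bigl(p-\rho(x_\pi)-k_\pi\bigr)=2(p-C).\qedhere
\]
\end{proof}

Let $p$ be the order of the pole of $J$. Then $t^pJ$ induces a nonzero map $I_P(\pi)\to I_{\bar P}(\pi)$ of degree at least $2(p-C)$. By \eqref{eq:range},
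\[
k(x)-d+2(p-C)\le-k(x)+d.
\]
In view of \eqref{eq:a}, this says that $p\le a(\phi)$. Part (a) follows.

Now suppose that $d=0$, so that $a(\phi)=C-k(x)$. The coefficient of $t^{-a(\phi)}$ in $J$ has degree at least $-2k(x)$. By \eqref{eq:range}, it annihilates $F^{k(x)+1}I_P(\pi)$, and $F^{k(x)}I_P(\pi)$ is all of $I_P(\pi)$. Its image is thus a quotient of the semisimple module $\gr^{k(x)}I_P(\pi)$. If $\sigma$ occurs in this module, then $\IC_\pi[k(x)]$ is a summand of $\res_P\IC_\sigma$. The second assertion of Proposition \ref{prop:micro} shows that $\sigma\in\Pi_\phi(G)$. This proves part (b), and completes the proof of Theorem \ref{thm:main}.

\section{Intertwining operators on Arthur packets}\label{sec:arthur}

We return to the notation of Theorems \ref{thm:hol} and \ref{thm:image}, with arbitrary infinitesimal character. Twisting by $\nu$ identifies the parameter spaces of $M$, so $\pi\in\Pi_\psi(M)$ implies $\pi_\nu\in\Pi_{\phi_{\psi,\nu}}(M)$.

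\begin{lemma}\label{lem:sl2}
If $\Re\langle\nu,\kappa\rangle>-1$ for all weights $\kappa$ of $\cn_P$, then $d(\phi_{\psi,\nu})=0$.
\end{lemma}

\begin{proof}
Let $\{\mathrm e,\mathrm h,\mathrm f\}$ be the $\mathfrak{sl}_2$-triple in $\cm$ defined by $\psi$. It commutes with $\check A$, with $\phi_{\psi,\nu}(j)$, and with $\lambda-\mathrm h/2$ and $\lambda'-\mathrm h/2$. Hence $\mathrm e\in\cg_{1,1}$ and $\Ad(y)\mathrm e=-\mathrm e$, so that $\mathrm e\in V^0$. Since $\psi$ is bounded on $W_\R$, we have
\[
\Re(\lambda+\lambda')=\mathrm h+2\Re\nu.
\]

Consider the part of $\cg_{p,q}$ of $\check A$-weight $-\kappa$, where $p,q\ge1$. On it, $\mathrm h$ acts by $p+q+2\Re\langle\nu,\kappa\rangle$, which is positive. By the representation theory of $\mathfrak{sl}_2$, this space is the image under $\ad\mathrm e$ of the part of $\cg_{p-1,q-1}$ of the same $\check A$-weight.

As $\ad\mathrm e$ anticommutes with $y$, the map $\ad\mathrm e\colon\fh^-\to V^-$ is surjective. The same is then true for generic $\xi\in V^0$.
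\end{proof}

Under the hypothesis of Lemma \ref{lem:sl2}, equation \eqref{eq:a} shows that $a(\phi_{\psi,\nu})$ is exactly the order of the pole of $r_{\bar P|P}(\phi_{\psi,\nu+t\eta})$ at $t=0$.

\begin{proof}[Proof of Theorem \ref{thm:hol}]
Both $J_{P'|P}$ and $r_{P'|P}$ factor along a minimal chain of adjacent parabolic subgroups from $P$ to $P'$. Each factor is induced from a Levi subgroup in which $M$ is maximal, and it involves only weights of $\cn_{P'|P}$. We may therefore assume that $M$ is maximal and $P'=\bar P$. The operator then depends on one complex variable. Part (a) follows from Theorem \ref{thm:main}(a) and the preceding observation.

In the region of part (b), both $R_{\bar P|P}$ and $R_{P|\bar P}$ are holomorphic. Their product is a scalar function, and it suffices to show that this function has order zero. By \cite{ArInt}, $J_{P|\bar P}J_{\bar P|P}$ is the product of the two normalizing factors attached to the Langlands parameter of $\pi_\nu$. Let $\bar\rho$ be the analogue of $\rho$ for $\bar P$. By Lemma \ref{lem:rho}, both $\rho+k$ and $\bar\rho-k$ are constant on $X_M$. Hence $\rho+\bar\rho$ takes the same value at $x_\pi$ and at $x$, as required.
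\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:image}]
By Theorem \ref{thm:hol}, the value of $R_{\bar P|P}(\pi,\psi,\nu)$ may be computed along the line $\nu+t\eta$. It is therefore a nonzero multiple of the coefficient of $t^{-a(\phi_{\psi,\nu})}$ in $J_{\bar P|P}(\pi_{\nu+t\eta})$. Part (a) follows from Lemma \ref{lem:sl2} and Theorem \ref{thm:main}(b). Part (b) follows from the definition of $\Pi_{\psi^+}(G)$ and from \cite{AIMV}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cs}]
Let $\Omega$ be the convex set of $\nu$ described in the statement. The representation $\pi$ is unitary by \cite{AIMV}. Compose $R_{w^{-1}Pw|P}(\pi,\psi,\nu)$ with translation by $w$ and with an isomorphism $w\pi\cong\pi$. By Theorem \ref{thm:hol}(b), this gives a continuous family of isomorphisms
\[
A(\nu)\colon I_P(\pi_\nu)\to I_P(\pi_{-\nu}),\qquad\nu\in\Omega.
\]
The target is the Hermitian dual of the source.

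Since $I_P(\pi)$ is irreducible, so is $I_P(\pi_\nu)$ for a dense set of $\nu\in\Omega$. Hence $A(\nu)^*=c(\nu)A(\nu)$ for a continuous function $c$ of absolute value $1$. Multiplying by a continuous square root of $c$, we may assume that $A(\nu)$ is Hermitian. The operator $A(0)$ is a scalar, so it is definite. By continuity on each $K$-type, $A(\nu)$ is definite throughout $\Omega$.
\end{proof}

\end{document}
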